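\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\HDR}{H_{\mathrm{DR}}}
\newcommand{\HHT}{H_{\mathrm{HT}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[On the conjecture of Ogus for $t$-motives]{On the conjecture of Ogus for Anderson $t$-motives}
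\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a finite extension of $\FF_q(\theta)$ and let $M$ be an Anderson $t$-motive over $L$. We prove the function field analogue of the conjecture of Ogus: a de Rham class of $M$ which is fixed by almost all crystalline Frobenius operators is a linear combination of Tate classes. It is enough that the class be fixed modulo $v$ for more than half of the places $v$, and this proportion is optimal. No purity, semisimplicity or uniformizability is assumed. We deduce the theorem from a sharp bound for the density of the places at which the finite periods of $M$ satisfy given linear conditions. The same bound shows that all algebraic relations among finite periods are motivic, and that Frobenius stable subspaces of the de Rham realization come from submotives.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
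Let $Y$ be a smooth projective variety over a number field $E$. For almost every finite place $v$, comparison with crystalline cohomology equips $\HDR^{2i}(Y/E)(i)\otimes E_v$ with a Frobenius operator, and the classes of algebraic cycles are fixed by all these operators. Ogus \cite{Ogu82} proposed that this property characterizes the classes of motivic origin (see also \cite[\S7.4]{And04}). His conjecture is the crystalline companion of the Hodge conjecture, the Tate conjecture and the period conjecture of Grothendieck. Besides the cases treated by Ogus, it has been verified for several families of abelian varieties by Tang \cite{Tan18} and, in a filtered form, for morphisms of $1$-motives by Andreatta, Barbieri-Viale and Bertapelle \cite{ABB17}. Both works use the algebraization techniques of Bost \cite{Bos01}. In a related direction, Rosen \cite{Ros19,Ros20} regards the matrix coefficients of Frobenius, reduced modulo varying primes, as \textit{finite periods}, and conjectures that their relations are motivic.

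Over function fields, the role of motives is played by the $t$-motives of Anderson \cite{And86}. For these, the analogue of the Tate conjecture is due to Taguchi \cite{Tag95} and Tamagawa \cite{Tam94}, that of the period conjecture to Papanikolas \cite{Pap08}, and that of the Hodge conjecture to Pink, Hartl and Juschka (see \cite{HJ20}). The de Rham realization goes back, for Drinfeld modules, to \cite{Gek89}. Its comparison with the crystalline realization is developed by Genestier and Lafforgue \cite{GL11} and by Hartl and Kim \cite{HK20}. Thus the conjecture of Ogus has a precise counterpart for $t$-motives. To our knowledge this counterpart has not been established, and the purpose of this paper is to prove it for all $t$-motives over all global function fields.

\subsection{Tate classes and crystalline Frobenius operators}
Let $A:=\FF_q[t]$ and $K:=\FF_q(\theta)$. Let $L$ be a finite, possibly inseparable, extension of $K$, viewed as an $A$-algebra through $t\mapsto\theta$. For $f\in L(t)$, we denote by $f^{(i)}$ the result of raising its coefficients to the power $q^i$, and we use the same notation for matrices.

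By \textit{a $t$-motive of rank $r$ over $L$} we mean a free $L[t]$-module $M$ of rank $r$ together with an isomorphism
\[
\tau_M:\tau^*M[(t-\theta)^{-1}]\longrightarrow M[(t-\theta)^{-1}],
\]
where $\tau^*M$ is the base change of $M$ along $f\mapsto f^{(1)}$. In a basis of $M$, the map $\tau_M$ is given by a matrix $\Phi\in\GL_r(L[t,(t-\theta)^{-1}])$, and we put $\tau(\alpha):=\Phi\alpha^{(1)}$ for $\alpha\in L(t)^r$. \textit{The de Rham realization} and \textit{the Hodge--Tate realization} of $M$ are
\[
\HDR(M):=\tau^*M/(t-\theta)\tau^*M,\qquad \HHT(M):=M/(t-\theta)M.
\]
The basis identifies both with $L^r$. Let $M^\tau$ be the $A$-module of those $\alpha\in M$ with $\tau(\alpha)=\alpha$. Each such $\alpha$ defines \textit{a Tate class}
\[
[\alpha]:=\alpha^{(1)}(\theta)\in\HDR(M).
\]

For almost all (that is, all but finitely many) places $v$ of $L$, there is an $L_v$-linear \textit{crystalline Frobenius} $\varphi_v$ on $\HDR(M)\otimes_LL_v$, whose definition is recalled in \S2.2. Congruences modulo $v$ refer to the chosen basis; a change of basis affects only finitely many places. All densities are Dirichlet densities. Our first result, proved in \S5, reads as follows.

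\begin{theorem}\label{T:Ogus}
Let $M$ be a $t$-motive over $L$ and let $\xi\in\HDR(M)$. The following statements are equivalent.
\begin{itemize}
\item[(i)] $\xi$ is an $L$-linear combination of Tate classes.
\item[(ii)] $\varphi_v(\xi)=\xi$ for almost all $v$.
\item[(iii)] $\varphi_v(\xi)\equiv\xi \pmod v$ for all $v$ in a set of upper density greater than $1/2$.
\end{itemize}
\end{theorem}

The equivalence of (i) and (ii) is the analogue of the conjecture of Ogus. The constant $1/2$ cannot be lowered (Example \ref{Ex:sharp}).

\subsection{Finite periods}
Let $\FF_v$ be the residue field of $v$ and $n_v:=[\FF_v:\FF_q]$. Leaving aside finitely many places, we call $v$ \textit{good} if the residue of $\theta$ generates $\FF_v$ over $\FF_q$. The good places have density one. At such a place we define \textit{the finite period matrix}
\begin{equation}\label{E:period}
\cP_v:=\big(\Phi^{(1)}\Phi^{(2)}\cdots\Phi^{(n_v-1)}\big)(\theta)\bmod v\ \in\GL_r(\FF_v).
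\end{equation}
It is an isomorphism from $\HHT(M)$ modulo $v$ to $\HDR(M)$ modulo $v$, and it takes the place of the divided Frobenius of the classical theory. For the Carlitz motive $\Phi=t-\theta$ and a monic prime $\mathfrak p\in\FF_q[\theta]$, one finds $\varphi_{\mathfrak p}=\mathfrak p$ and $\cP_{\mathfrak p}=d\mathfrak p/d\theta\bmod\mathfrak p$.

Relations with coefficients in $L$ require submotives with coefficients in $L$. Let $\FF=\FF_{q^m}$ be the field of constants of $L$ and let $\cF$ be the fraction field of $L\otimes_\FF L$. We embed $L(t)$ in $\cF$ by $t\mapsto\theta\otimes1$ and $c\mapsto1\otimes c$ for $c\in L$. Then $\tau^m$ extends to an $(L\otimes 1)$-linear operator on $M\otimes_{L[t]}\cF$. By \textit{a submotive} we always mean an $\cF$-subspace $N$ which is stable under $\tau^m$. Specializing $N$ along the diagonal, with respect to the two lattices $\tau^*M$ and $M$, gives subspaces $\HDR(N)\subseteq\HDR(M)$ and $\HHT(N)\subseteq\HHT(M)$ of the same dimension as $N$ (see \S2.3). Our second result is proved in \S4.

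\begin{theorem}\label{T:periods}
Let $\eta\in\HHT(M)$ be non-zero. There is a smallest submotive $N$ with $\eta\in\HHT(N)$, and it has the following properties.
\begin{itemize}
\item[(i)] $\cP_v\eta\in\HDR(N)\bmod v$ for almost all good $v$.
\item[(ii)] For every $L$-subspace $V\subseteq\HDR(M)$, the set of good places $v$ with $\cP_v\eta\in V\bmod v$ has upper density at most
\[
\frac{\dim\big(V\cap\HDR(N)\big)}{\dim N}.
\]
\end{itemize}
\end{theorem}

In particular, let $\lambda$ be a linear form on $\HDR(M)$. Either the relation $\lambda(\cP_v\eta)=0$ is forced by a submotive, or it fails on a set of lower density at least $1/r$. Every polynomial over $L$ in the entries of $\cP_v$ is such a matrix coefficient for a direct sum of tensor powers of $M$. Hence all algebraic relations among finite periods come from submotives, which is the analogue of Rosen's conjecture.

\subsection{Frobenius stable subspaces}
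We obtain Theorem \ref{T:Ogus} from a statement about subspaces, which may be compared with Bost's theorem on Lie subalgebras that are closed under $p$-th powers for almost all $p$ \cite{Bos01}.

\begin{theorem}\label{T:sub}
Let $V\subseteq\HDR(M)$ be an $L$-subspace. Assume that $\varphi_v(V\otimes L_v)$ and $V$ have the same reduction modulo $v$ for all $v$ in a set of upper density greater than $1/2$. Then $V=\HDR(N)$ for some submotive $N$.
\end{theorem}

Let us describe the proof of Theorem \ref{T:periods}, on which the other results depend. A matrix coefficient of the product \eqref{E:period}, viewed as a function on the curve attached to $L$, usually has degree larger than the number of points at which it is evaluated. Counting its zeros therefore gives nothing. We cut the product in the middle. The two halves live on two Frobenius graphs in the square of the curve, and the points to be counted lie on both graphs. We impose the linear conditions along one graph and count zeros along the other.

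This argument belongs to Stepanov's method, in the form given to it by Bombieri \cite{Bom74}, from whom we take Lemma \ref{L:Bombieri}. Mit'kin \cite{Mit92} and Heath-Brown \cite{HB96} applied that method to truncated transcendental series. The non-vanishing of our auxiliary function is proved with the section operators familiar from Christol's theorem \cite{Chr79}, and this step also produces the submotive $N$.

\begin{remark}
(i) Our proofs use the Frobenius endomorphism of $L$ in an essential way and say nothing about the conjectures over number fields.

(ii) The choice $A=\FF_q[t]$ is not a restriction in Theorem \ref{T:Ogus}. Given a general coefficient ring $A'$, choose $t\in A'$ so that its fraction field is separable over $\FF_q(t)$. An $A'$-motive is then a $t$-motive $M$ with the same $\tau$-invariants. Its de Rham realization is the direct summand of $\HDR(M)$ on which $A'$ acts through the characteristic map, and it suffices to project onto this summand.
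\end{remark}

\subsection{Outline of the paper}
In \S2, we collect the facts we need on Tate classes, crystalline Frobenius operators and submotives. In \S3, we prove a zero estimate and construct the submotive generated by a vector. In \S4, we build the auxiliary function and prove Theorem \ref{T:periods}. In \S5, we deduce Theorems \ref{T:sub} and \ref{T:Ogus} and give two applications.

\section{Preliminaries and Background}
This section fixes the notation for the rest of the paper. We put $Q:=q^m=|\FF|$ and let $X$ be the smooth projective curve over $\FF$ with function field $L$. We denote its genus by $g$ and its $Q$-power Frobenius by $F$. Choose $s\in L$ with $ds\ne0$ and an affine open subset $U=\Spec(R)$ of $X$ such that $\theta,s\in R$, the form $ds$ has no zero on $U$, and
\[
\Phi\in\GL_r(R[t,(t-\theta)^{-1}]).
\]
We also fix $\kappa\ge0$ such that $(t-\theta)^\kappa\Phi^{\pm1}$ have entries in $R[t]$. From now on all places are closed points of $U$, and their degrees are taken over $\FF$.

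If a place of degree $d$ is not good, then the residue of $\theta$ lies in a proper subfield of $\FF_{Q^d}$. There are $O(Q^{d/2})$ such places, so the good places do have density one.

\subsection{Tate classes}
Direct sums, duals, tensor products and exterior powers of $t$-motives are given by the corresponding operations on $\Phi$. The unit object $\mathbf 1$ has $\Phi=1$, and $\Hom(M,M')=(M^\vee\otimes M')^\tau$. The next lemma is standard.

\begin{lemma}\label{L:Tate}
The following statements hold.
\begin{itemize}
\item[(i)] Every $\tau$-invariant vector in $L(t)^r$ is an $\FF_q(t)$-multiple of an element of $M^\tau$.
\item[(ii)] The map $M^\tau\otimes_AL\to\HDR(M)$ induced by $\alpha\mapsto[\alpha]$ is injective.
\end{itemize}
\end{lemma}
\begin{proof}
Write a non-zero invariant vector as $\alpha=D\alpha_0$, where $\alpha_0\in L[t]^r$ has coprime entries and $D$ is a quotient of monic polynomials. The entries of $\alpha_0^{(1)}$ are also coprime. Hence $D\alpha_0=D^{(1)}\Phi\alpha_0^{(1)}$ shows that $D/D^{(1)}$ is a unit of $L[t,(t-\theta)^{-1}]$. It has degree zero and leading coefficient one, so $D=D^{(1)}$. Thus $D\in\FF_q(t)$, which proves (i).

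If $\alpha\in M^\tau$, this also gives $[\alpha]=D(\theta)\alpha_0^{(1)}(\theta)\neq0$. Now $A$-linearly independent elements of $M^\tau$ are linearly independent over $L(t)$, as one sees by applying $\tau$ to a shortest relation. Their exterior product is therefore a non-zero invariant of an exterior power of $M$. Its class is non-zero, and (ii) follows.
\end{proof}

\subsection{The crystalline Frobenius}
Let $\cO_v$ be the valuation ring of $L_v$. We regard $\FF_v$ as a subfield of $\cO_v$ and write $c\mapsto\bar c$ for the residue map $R\to\FF_v$. Applying it to coefficients gives $\bar\Phi\in\GL_r(\FF_v[t,(t-\bar\theta)^{-1}])$. Since $\theta$ is transcendental over $\FF_q$, the matrices
\[
\Psi_{v,j}:=\big(\Phi^{(1)}\cdots\Phi^{(j)}\big)(\theta)\cdot\big(\bar\Phi^{(1)}\cdots\bar\Phi^{(j)}\big)(\theta)^{-1},\qquad
\Pi_v:=\big(\bar\Phi^{(1)}\cdots\bar\Phi^{(n_v)}\big)(\theta)
\]
are well-defined elements of $\GL_r(L_v)$. Here $\Pi_v$ is the Frobenius endomorphism of the reduction of $M$. The limit $\Psi_v:=\lim_j\Psi_{v,j}$ is the comparison isomorphism of \cite{GL11,HK20}, written in a basis. We set
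\[
\varphi_v:=\Psi_v\Pi_v\Psi_v^{-1}.
\]
Both $\varphi_v$ and $\cP_v$ are visibly compatible with the operations of \S2.1.

\begin{lemma}\label{L:crys}
The following statements hold.
\begin{itemize}
\item[(i)] The limit $\Psi_v$ exists in $\GL_r(L_v)$, and $v(\Psi_v-\Psi_{v,j})\to\infty$ uniformly in $v$.
\item[(ii)] For almost all good $v$, we have $\Psi_v\equiv1\pmod v$ and $\Pi_v=P_v\bar\Phi(\theta)$, where $P_v\in\GL_r(\cO_v)$ reduces to $\cP_v$.
\item[(iii)] If $\alpha\in M^\tau$, then $\varphi_v[\alpha]=[\alpha]$ for almost all $v$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\epsilon:=\kappa[L:K]$. The valuations of $\theta-\theta^{q^i}$ for $i\geq1$, and of $\theta-\bar\theta^{q^i}$ for $i\ge0$, are equal to $0$ or to $v(\theta-\bar\theta)\le[L:K]$. Hence, for these $i$, the matrices $\Phi^{(i)}(\theta)^{\pm1}$ and $\bar\Phi^{(i)}(\theta)^{\pm1}$ have valuation at least $-\epsilon$. Since $v(c^{q^i}-\bar c^{\,q^i})\ge q^i$ for $c\in R$, we also have
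\[
v\big(\Phi^{(i)}(\theta)-\bar\Phi^{(i)}(\theta)\big)\ge q^i-2\epsilon,\qquad i\ge1.
\]
It follows that $v(\Psi_{v,j}-\Psi_{v,j-1})\ge q^j-(2j+1)\epsilon$. The same estimate holds for the inverses, and (i) follows.

If $v$ is good and $0<i<n_v$, then $\Phi^{(i)}(\theta)$ and $\bar\Phi^{(i)}(\theta)$ lie in $\GL_r(\cO_v)$ and are congruent modulo $v$. Thus $\Psi_{v,j}\equiv1$ for $j<n_v$, and (i) gives $\Psi_v\equiv 1$ once $n_v$ is large. As $\bar\Phi^{(n_v)}=\bar\Phi$, we obtain (ii).

Finally, suppose that $\alpha\in M^\tau$ has $v$-integral coefficients. Then $\bar\alpha=\bar\Phi\bar\alpha^{(1)}$, so $\Pi_v$ fixes $\bar\alpha^{(1)}(\theta)$. Moreover,
\[
\Psi_{v,j}\,\bar\alpha^{(1)}(\theta)-[\alpha]=\big(\Phi^{(1)}\cdots\Phi^{(j)}\big)(\theta)\cdot(\bar\alpha-\alpha)^{(j+1)}(\theta)
\]
has valuation at least $q^{j+1}-j\epsilon$. Hence $\Psi_v\bar\alpha^{(1)}(\theta)=[\alpha]$, which proves (iii).
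\end{proof}

\subsection{Frobenius graphs and submotives}
Let $H$ be the reduced divisor $X\setminus U$ and let $\gamma$ be its degree. For integers $a,b\ge0$, we put
\[
R_a:=H^0(X,\cO_X(aH)),\qquad S:=R\otimes_\FF R,\qquad S_{b,a}:=R_b\otimes_\FF R_a.
\]
By the Riemann--Roch theorem, $\gamma a-g\le\dim_\FF R_a\le\gamma a+1$. A non-zero element of $R_a$ has at most $\gamma a$ zeros in $U(\overline\FF)$. The ring $S$ is a regular domain with fraction field $\cF$.

For $j\in\mathbb Z$ and $e\ge0$, we define ring homomorphisms $\sigma:S\to S$, $\rho_j:S\to\overline L$ and $\iota_e:S\to R$ by
\[
\sigma(c\otimes c'):=c\otimes c'^{\,Q},\qquad \rho_j(c\otimes c'):=c\,c'^{\,Q^j},\qquad \iota_e(c\otimes c'):=c^{Q^e}c'.
\]
For $n\geq 0$, the map $\rho_n$ is restriction to the graph of $F^n$, while $\iota_e$ is restriction to the transposed graph of $F^e$. We have $\rho_j\circ\sigma=\rho_{j+1}$ and $\iota_e(f)=\rho_{-e}(f)^{Q^e}$. On the intersection of the two graphs,
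\begin{equation}\label{E:meet}
\iota_e(f)(F^nx)=\rho_n(f)(x),\qquad f\in S,\quad x\in U(\FF_{Q^{e+n}}).
\end{equation}

\begin{lemma}[{cf. \cite{Bom74}}]\label{L:Bombieri}
If $Q^n>\gamma b$, then $\rho_n$ is injective on $R_b\otimes R$. If $Q^e>\gamma a$, then $\iota_e$ is injective on $R\otimes R_a$.
\end{lemma}
\begin{proof}
By symmetry, it suffices to treat $\rho_n$. Extend scalars to $\overline\FF$ and fix $x\in U(\overline\FF)$. The space $R_b\otimes\overline\FF$ has a basis $c_1,c_2,\dots$ whose orders at $x$ are distinct and lie in $[0,\gamma b]$. The order of a non-zero function $c'\circ F^n$ is divisible by $Q^n$. So the non-zero terms of a sum $\sum_ic_i\cdot(c_i'\circ F^n)$ have distinct orders at $x$ and cannot cancel.
\end{proof}

The localization $S_{(j)}$ of $S$ at $\Ker(\rho_j)$ is a discrete valuation ring. For an $\cF$-subspace $N\subseteq\cF^r$, let $N_j\subseteq\overline L^r$ be the span of $\rho_j(N\cap S_{(j)}^r)$. Then $\dim N_j=\dim N$. When $j\ge0$, the space $N_j$ is defined over $L$, and we view it as a subspace of $L^r$.

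The operator $\tau^m$ acts on $\cF^r$ by $\alpha\mapsto\Phi\Phi^{(1)}\cdots\Phi^{(m-1)}\sigma(\alpha)$. We clear denominators and put
\[
\Theta:=\prod_{i=0}^{m-1}(t-\theta^{q^i})^\kappa\cdot\Phi\Phi^{(1)}\cdots\Phi^{(m-1)},\qquad B:=\big(\Phi^{(1)}\cdots\Phi^{(m-1)}\big)(\theta)\in\GL_r(L).
\]
Under the embedding of \S1.3, the entries of $\Theta$ lie in $S$, and $\rho_j(\Theta)$ is invertible for every $j\neq0$. For a subspace $N\subseteq\cF^r$, let $TN$ be the $\cF$-span of $\Theta\sigma(N)$. The operation $T$ preserves dimensions and sums, and $N$ is a submotive if and only if $TN=N$. The span of $\sigma(N)$ has $j$-th specialization $N_{j+1}$, so a submotive satisfies
\begin{equation}\label{E:transport}
N_j=\rho_j(\Theta)N_{j+1},\qquad j\ne0.
\end{equation}
Its realizations are, by definition,
\begin{equation}\label{E:real}
\HHT(N):=N_0,\qquad \HDR(N):=(\Phi^{-1}N)_0=BN_1.
\end{equation}
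We also note that, for a good place $v$ of degree $d$,
\begin{equation}\label{E:PTheta}
B\rho_1(\Theta)\cdots\rho_{d-1}(\Theta)\bmod v\ \in\ \FF_v^\times\cdot\cP_v.
\end{equation}

\begin{lemma}\label{L:descent}
Every $\tau^m$-invariant vector in $\cF^r$ has the form $\sum_i(c_i\otimes1)\alpha_i$ with $c_i\in L$ and $\alpha_i\in M^\tau$.
\end{lemma}
\begin{proof}
The ring $L\otimes_{\FF(t)}L(t)$, where $t$ acts on the first factor by $\theta$, is a localization of the domain $L\otimes_\FF L$ and is finite over $L(t)$. Hence it equals $\cF$. Expanding in a basis of $L$ over $\FF(\theta)$, we reduce to a $\tau^m$-invariant vector in $L(t)^r$. Such vectors form an $\FF(t)$-vector space on which $\tau$ acts semilinearly with $\tau^m=1$. By Galois descent for $\FF(t)/\FF_q(t)$, this space is spanned by $\tau$-invariant vectors. We conclude by Lemma \ref{L:Tate}(i).
\end{proof}

\section{A zero estimate}
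Our aim in this section is to find all linear relations of small degree satisfied by the second half of the product \eqref{E:period}. We fix a non-zero $\eta\in R^r$. Here and in \S4, implied constants depend only on the data fixed in \S2, on $\eta$ and on the subspace $V$ under consideration.

Define $u_e\in R^r$ by
\[
u_0:=\eta,\qquad u_e:=\iota_e(\Theta)\,u_{e-1}^{(m)}.
\]
By induction, the entries of $u_e$ lie in $R_{O(eQ^e)}$ for $e\geq 1$, and
\begin{equation}\label{E:root}
u_e^{(-me)}=\rho_{-e}(\Theta)\cdots\rho_{-1}(\Theta)\eta.
\end{equation}
In particular $u_e\neq0$. Induction on $e$ together with \eqref{E:meet} also gives
\begin{equation}\label{E:half}
u_e(F^nx)=\big(\rho_n(\Theta)\cdots\rho_{n+e-1}(\Theta)\eta\big)(x),\qquad x\in U(\FF_{Q^{e+n}}).
\end{equation}

\begin{definition}
For a row vector $\mu\in S^r$, we put $\langle\mu\rangle_e:=\iota_e(\mu)u_e\in R$. We call $\mu$ \textit{a relation of level $e$} if $\langle\mu\rangle_e=0$.
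\end{definition}

\subsection{Section operators}
Since $s:U\to\mathbb A^1$ is \'etale, every $f\in R$ has a unique expansion $f=\sum_{i=0}^{Q-1}s^if_i^Q$ with $f_i\in R$. The maps $f\mapsto f_i$ are $\FF$-linear. They come from $\cO_U$-linear maps $F_*\cO_U\to\cO_U$, which extend to maps $F_*\cO_X\to\cO_X(cH)$ for some $c\geq 0$. Twisting by $aH$, we see that $f\in R_{Qa}$ implies $f_i\in R_{a+c}$. We enlarge $c$ so that $\Theta$ has entries in $S_{c,c}$.

Applying these maps to the second factor of $S$, we attach to each row vector $\mu\in S^r$ row vectors $\mu_0,\dots,\mu_{Q-1}\in S^r$, its \textit{sections}, such that
\begin{equation}\label{E:sections}
\mu\Theta=\sum_{i=0}^{Q-1}(1\otimes s^i)\,\sigma(\mu_i).
\end{equation}
The maps $\mu\mapsto\mu_i$ are $(R\otimes1)$-linear. For $e\ge1$, equation \eqref{E:sections} gives
\[
\langle\mu\rangle_e=\sum_{i=0}^{Q-1}s^i\langle\mu_i\rangle_{e-1}^Q.
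\]
Hence $\mu$ is a relation of level $e$ if and only if all its sections are relations of level $e-1$.

If $\mu\in S_{b,a}^r$, then $\mu_i\in S^r_{b+c,a'}$ with $a':=\lceil(a+c)/Q\rceil+c$. Fix $a_0\geq 1$ with $\lceil(a_0+c)/Q\rceil+c<a_0$. Then, for $j\ge1$,
\begin{equation}\label{E:contract}
a\le a_0\ \Rightarrow\ a'\le a_0,\qquad\qquad a<Q^j+a_0\ \Rightarrow\ a'<Q^{j-1}+a_0.
\end{equation}

Let $\cK_e$ be the set of relations of level $e$ with entries in $R\otimes R_{a_0}$, and define
\[
W_e:=\{z\in\cF^r\mid\mu z=0\text{ for all }\mu\in\cK_e\}.
\]
The sections of an element of $\cK_e$ lie in $\cK_{e-1}$. By \eqref{E:sections}, it follows that $TW_{e-1}\subseteq W_e$. Thus $\dim W_e$ is non-decreasing, and we may fix $e_0\geq 1$ with $Q^{e_0}>\gamma ra_0$ such that
\begin{equation}\label{E:stable}
W_{e+1}=TW_e,\qquad e\ge e_0.
\end{equation}

\begin{proposition}\label{P:zero}
Let $e\ge e_0$. The following statements hold.
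\begin{itemize}
\item[(i)] Every $\mu\in S^r$ which vanishes on $W_e$ is a relation of level $e$.
\item[(ii)] Every relation of level $e$ with entries in $R\otimes R_{Q^{e-e_0}}$ vanishes on $W_e$.
\item[(iii)] $W_e$ is defined by linear equations with coefficients in $S_{O(e),a_0}$.
\end{itemize}
\end{proposition}
\begin{proof}
For (i), we may assume that $W_e\neq\cF^r$. Choose a matrix $C$ whose rows lie in $\cK_e$ and form a basis of the annihilator of $W_e$. Let $\delta$ be a non-zero maximal minor of $C$. By Cramer's rule, $\delta\mu$ is an $S$-linear combination of the rows of $C$, so $\iota_e(\delta)\langle\mu\rangle_e=0$. As $\delta\in R\otimes R_{ra_0}$, Lemma \ref{L:Bombieri} gives $\iota_e(\delta)\ne0$.

For (ii), put $\ell:=e-e_0$ and let $\mu$ be the given relation. By \eqref{E:contract}, its $\ell$-fold iterated sections lie in $\cK_{e_0}$, so they vanish on $W_{e_0}$. By \eqref{E:sections}, a row vector vanishes on $TW$ whenever all its sections vanish on $W$. Hence $\mu$ vanishes on $T^\ell W_{e_0}=W_e$.

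For (iii), observe that $\cK_e$ is the kernel of the $R$-linear map
\[
R\otimes R_{a_0}^r\longrightarrow R^{Q^e}
\]
which sends $\mu$ to the family of the $\langle\mu'\rangle_0$, where $\mu'$ runs over the $e$-fold iterated sections of $\mu$. In a fixed $\FF$-basis of $R_{a_0}^r$, its matrix has entries in $R_{O(e)}$, and the number of columns does not depend on $e$. By Cramer's rule, its kernel over $L$ has a basis with entries in $R_{O(e)}$.
\end{proof}

\subsection{The submotive generated by a vector}
We now put $N:=\sum_{e\ge e_0}W_e$.

\begin{proposition}\label{P:generated}
The space $N$ is the smallest submotive with $\eta\in N_0$. Moreover,
\[
N=W_e+W_{e+1}+\dots+W_{e+r-1}\qquad\text{for every }e\ge e_0.
\]
\end{proposition}
\begin{proof}
By \eqref{E:stable}, $TN\subseteq N$, so $TN=N$. Consequently $N=T^{e-e_0}N=\sum_{i\ge0}W_{e+i}$. The partial sums $Z_k:=\sum_{i<k}W_{e+i}$ satisfy $Z_0=0$ and $Z_{k+1}=W_e+TZ_k$. They therefore increase strictly until they become constant, which gives $N=Z_r$.

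The space $N_{-e}$ is the common kernel of the $\rho_{-e}(\mu)$, where $\mu\in S^r$ vanishes on $N$. Every such $\mu$ is a relation of level $e$ by Proposition \ref{P:zero}(i). Hence $u_e^{(-me)}\in N_{-e}$, and \eqref{E:transport} and \eqref{E:root} give $\eta\in N_0$.

Let $N'$ be any submotive with $\eta\in N'_0$, and let $\mu\in S^r$ vanish on $N'$. By \eqref{E:transport} and \eqref{E:root}, $\mu$ is a relation of every level. By Proposition \ref{P:zero}(ii), it vanishes on $W_e$ for all large $e$, and hence on $N$. Thus $N\subseteq N'$.
\end{proof}

\section{Linear conditions on finite periods}
In this section we prove Theorem \ref{T:periods}. We keep the notation of \S3. Let $V\subseteq\HDR(M)$ be a subspace and choose a matrix $\Lambda$ over $R$ whose kernel in $L^r$ is $B^{-1}V$. For $n\geq1$, put
\[
\Lambda_n:=\Lambda\rho_1(\Theta)\cdots\rho_{n-1}(\Theta).
\]
Its entries lie in $R_{O(Q^n)}$. By \eqref{E:transport} and \eqref{E:real},
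\begin{equation}\label{E:dim}
\dim(\Ker(\Lambda_n)\cap N_n)=\dim(V\cap\HDR(N)).
\end{equation}
The quantity to be estimated is
\[
\pi_d:=Q^{-d}\cdot\#\{x\in U(\FF_{Q^d})\mid(\Lambda_d\eta)(x)=0\}.
\]

\subsection{The auxiliary function}
For an individual $d$, the number $\pi_d$ may be close to one (see Example \ref{Ex:sharp}). We therefore bound a moving average.

\begin{proposition}\label{P:count}
There are non-negative integers $h_0,\dots,h_{r-1}$ with sum $\dim N$ such that, for all large $d$,
\[
\sum_{i=0}^{r-1}h_i\pi_{d-i}\le\dim(V\cap\HDR(N))+O(dQ^{-d/2}).
\]
\end{proposition}
\begin{proof}
Let $d$ be large and put $n:=\lfloor d/2\rfloor$. Consider the flag
\[
N^{-1}:=0,\qquad N^i:=W_{d-n}+W_{d-n-1}+\dots+W_{d-n-i},\quad 0\le i<r.
\]
By Proposition \ref{P:generated}, $N^{r-1}=N$. We define
\begin{align*}
h_i&:=\dim N^i-\dim N^{i-1},\\
k_i&:=\dim(\Ker(\Lambda_n)\cap N^i_n)-\dim(\Ker(\Lambda_n)\cap N_n^{i-1}).
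\end{align*}
By \eqref{E:stable}, the $h_i$ do not depend on $d$. We have $0\le k_i\le h_i$ and $\sum_ih_i=\dim N$, while $\sum_ik_i$ is given by \eqref{E:dim}. Hence it suffices to fix $i$ with $h_i>0$ and to prove that
\begin{equation}\label{E:goal}
\pi_{d-i}\le k_i/h_i+O(dQ^{-d/2}).
\end{equation}
We write $h:=h_i$, $k:=k_i$ and $e:=d-n-i$. Note that $|e-n|\le r$.

\textit{Step 1: equations for the flag.} Call a matrix \textit{small} if its entries lie in $S_{O(d),O(1)}$. By Cramer's rule, a subspace of $\cF^r$ has a small basis if and only if its annihilator does. By Proposition \ref{P:zero}(iii), the summands of $N^i$ have small bases, and hence so do $N^i$ and $N^{i-1}$. We may thus choose a small matrix $C'$ whose rows form a basis of the annihilator of $N^i$, and a small $h\times r$ matrix $C$ whose rows complete them to a basis of the annihilator of $N^{i-1}$.

By Lemma \ref{L:Bombieri}, applied to a maximal minor, all these rows remain independent under $\rho_n$. Therefore
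\[
\Ker(\rho_n(C'))=N^i_n,\qquad \Ker(\rho_n(C))\cap N^i_n=N^{i-1}_n.
\]
Let $D$ be the matrix formed by the rows of $\Lambda_n$ and those of $\rho_n(C')$. Its entries lie in $R_{O(Q^n)}$, and its kernel is $\Ker(\Lambda_n)\cap N_n^i$. By Cramer's rule, there is a matrix $Z$ with entries in $R_{O(Q^n)}$ whose columns form a basis of this kernel. The matrix $\rho_n(C)Z$ has rank $k$.

Let $\mathcal E\subset U(\overline\FF)$ be the set of points at which the rank of $D$ or of $Z$ drops. Then $\#\mathcal E=O(Q^n)$, and the columns of $Z(x)$ span $\Ker(D(x))$ for all $x\notin\mathcal E$.

\textit{Step 2: construction.} Choose a constant $a_1$ such that $C$ has entries in $R\otimes R_{a_1}$, and set
\[
a:=Q^{e-e_0}-a_1,\qquad b:=\Big\lceil\frac{kQ^n}{h\gamma}\Big\rceil+b_0,
\]
where $b_0\ge g$ is a constant to be chosen. We look for a non-zero row vector $\mu\in S_{b,a}^h$ with
\begin{equation}\label{E:system}
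\rho_n(\mu C)Z=0.
\end{equation}
The $\FF$-dimension of $S_{b,a}^h$ is at least
\[
h(\gamma b-g)(\gamma a-g)\ge k\gamma aQ^n+(b_0-g)(\gamma a-g)-O(Q^n).
\]
Since $\rho_n(C)Z$ has rank $k$, the system \eqref{E:system} amounts to the vanishing of $k$ elements of $R_{b+aQ^n+O(Q^n)}$. The number of $\FF$-linear conditions is therefore at most
\[
k\gamma aQ^n+O(Q^n+b_0).
\]
The implied constants do not depend on $b_0$, and $a/Q^n$ is bounded below by a positive constant. So a sufficiently large fixed $b_0$ provides a non-zero solution for all large $d$. We put
\[
G:=\langle\mu C\rangle_e=\iota_e(\mu C)u_e\in R_{bQ^e+O(dQ^e)}.
\]

\textit{Step 3: non-vanishing.} Suppose that $G=0$. Then $\mu C$ is a relation of level $e$ with entries in $R\otimes R_{Q^{e-e_0}}$. By Proposition \ref{P:zero}(ii), it vanishes on $W_e$. It also vanishes on $N^{i-1}$, and hence on $N^i=N^{i-1}+W_e$. So $\mu C$ is a combination of the rows of $C'$, which forces $\mu=0$. This is a contradiction. Thus $G\ne0$, and the number of its zeros in $U(\overline\FF)$ is at most
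\begin{equation}\label{E:zeros}
\gamma bQ^e+O(dQ^e)=\frac kh\,Q^{d-i}+O(dQ^{d/2}).
\end{equation}

\textit{Step 4: counting.} Let $x\in U(\FF_{Q^{d-i}})\setminus\mathcal E$ satisfy $(\Lambda_{d-i}\eta)(x)=0$, and put $y:=F^nx$. Since $e+n=d-i$, equation \eqref{E:half} gives $\Lambda_n(x)u_e(y)=0$. The rows of $C'$ vanish on $W_e$, so $\iota_e(C')u_e=0$ by Proposition \ref{P:zero}(i). By \eqref{E:meet}, this yields $\rho_n(C')(x)u_e(y)=0$.

Hence $u_e(y)$ lies in $\Ker(D(x))$, which is spanned by the columns of $Z(x)$. By \eqref{E:meet} and \eqref{E:system},
\[
G(y)=\rho_n(\mu C)(x)\,u_e(y)=0.
\]
The map $x\mapsto F^nx$ is injective, so \eqref{E:goal} follows from \eqref{E:zeros} and $\#\mathcal E=O(Q^n)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:periods}}
Multiplying $\eta$ by an element of $L^\times$ affects only finitely many places, so we may assume that $\eta\in R^r$. The existence of $N$ is then Proposition \ref{P:generated}.

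For (i), view $N$ as a rational map from the smooth surface $U\times U$ to a Grassmannian. It is defined outside a finite set. Let $x\in U(\FF_{Q^d})$ lie above a good place of degree $d$, and suppose that $x$ is not the first coordinate of a point of that finite set. For $0<j<d$, the matrix $\Theta(x,F^jx)$ is invertible, and $TN=N$ gives
\[
N(x,F^jx)=\Theta(x,F^jx)\,N(x,F^{j+1}x).
\]
The spaces $N(x,F^dx)=N(x,x)$ and $N(x,Fx)$ are the reductions of $N_0$ and $N_1$. Thus (i) follows from \eqref{E:real} and \eqref{E:PTheta}.

For (ii), let $\Sigma$ be the set of places in question. By \eqref{E:PTheta}, for large $d$ it contains at most $\pi_dQ^d/d$ places of degree $d$. Hence its upper density is at most
\[
\limsup_{z\to1^-}\ \frac{\sum_{d\ge1}\pi_dz^d/d}{-\log(1-z)}.
\]
The sequence $\pi_d$ is bounded. For fixed $i$, the sum $\sum_d|z^d/d-z^{d+i}/(d+i)|$ is bounded on $0<z<1$. Therefore Proposition \ref{P:count} gives
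\begin{align*}
\dim N\cdot\sum_{d\ge1}\pi_d\frac{z^d}d&=\sum_{d\ge r}\Big(\sum_{i=0}^{r-1}h_i\pi_{d-i}\Big)\frac{z^d}d+O(1)\\
&\le-\dim(V\cap\HDR(N))\log(1-z)+O(1),
\end{align*}
which proves (ii). \qed

\begin{example}\label{Ex:sharp}
Let $L=K$, let $\Phi$ be the permutation matrix of an $r$-cycle and let $\eta$ be a standard basis vector. Then $\cP_v=\Phi^{n_v-1}$, and Theorem \ref{T:periods}(i) shows that $N=\cF^r$. If $V$ is spanned by $k$ standard basis vectors, the condition $\cP_v\eta\in V$ restricts $n_v$ to $k$ classes modulo $r$. So the bound $k/r$ of Theorem \ref{T:periods}(ii) is attained.

For $r=2$, the operator $\varphi_v=\Phi^{n_v}$ fixes the first basis vector exactly when $n_v$ is even. Hence the constant $1/2$ in Theorem \ref{T:Ogus} is optimal.
\end{example}

\section{Frobenius stable subspaces and Tate classes}
It remains to pass from finite periods to crystalline Frobenius operators. By \textit{the reduction} of a subspace $Y\subseteq L_v^r$ we mean the image of $Y\cap\cO_v^r$ in $\FF_v^r$.

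\subsection{Proofs of the main results}
We begin with a consequence of Theorem \ref{T:periods}.

\begin{proposition}\label{P:pair}
Let $V\subseteq\HDR(M)$ and $V'\subseteq\HHT(M)$ be subspaces. Assume that $\cP_v$ maps the reduction of $V'$ onto that of $V$ for a set of good places of upper density greater than $1/2$. Then $V=\HDR(N)$ for some submotive $N$.
\end{proposition}
\begin{proof}
We may assume that $k:=\dim V=\dim V'$ is positive. Apply Theorem \ref{T:periods} to the $t$-motive $\wedge^kM$, a generator $\eta$ of $\wedge^kV'$ and the line $\wedge^kV$. Let $N'$ be the resulting submotive. The fraction in Theorem \ref{T:periods}(ii) exceeds $1/2$ and has numerator at most one. Thus $\dim N'=1$ and $\HDR(N')=\wedge^kV$.

By \eqref{E:transport} and \eqref{E:real}, the line $N'_j$ is spanned by a decomposable vector for every $j\ge1$. Choose a generator $z\in\wedge^kS^r$ of $N'$. The values of the Pl\"ucker quadrics at $z$ are killed by every $\rho_j$ with $j\ge1$, so they vanish by Lemma \ref{L:Bombieri}. Hence $N'=\wedge^kN$ for a unique $k$-dimensional subspace $N\subseteq\cF^r$. Uniqueness gives $TN=N$. Since specialization commutes with exterior powers, $\HDR(N)=V$.
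\end{proof}

The operator $\varphi_v$ need not be $v$-integral, and its definition involves a limit in $L_v$. The next lemma shows that its effect on reductions is nevertheless governed by $\cP_v$ and by data defined over $L$.

\begin{lemma}\label{L:reduction}
For every subspace $V\subseteq\HDR(M)$, there is a subspace $V'\subseteq\HHT(M)$ such that, for almost all good $v$, the reduction of $\varphi_v(V\otimes L_v)$ is the image under $\cP_v$ of the reduction of $V'$.
\end{lemma}
\begin{proof}
Recall that $\bar\Phi(\theta)^{\pm1}$ have valuation at least $-\epsilon$, where $\epsilon=\kappa[L:K]$. By Lemma \ref{L:crys}(i), we can fix $J$ with $v(\Psi_v-\Psi_{v,J})>2\epsilon$ for all $v$. For almost all good $v$, Lemma \ref{L:crys}(ii) then gives
\[
\bar\Phi(\theta)\Psi_v^{-1}\Psi_{v,J}\bar\Phi(\theta)^{-1}\equiv1\pmod v.
\]
Using Lemma \ref{L:crys}(ii) once more, we obtain
\begin{equation}\label{E:factor}
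\varphi_v=P_v'\,\bar\Phi(\theta)\Psi_{v,J}^{-1},
\end{equation}
where $P'_v\in\GL_r(\cO_v)$ reduces to $\cP_v$.Put $\Gamma:=\Phi\Phi^{(1)}\cdots\Phi^{(J)}\in\GL_r(\cF)$ and $Y:=(\Phi^{(1)}\cdots\Phi^{(J)})(\theta)^{-1}V\subseteq L^r$. Consider the homomorphism
\[
\beta_v:S\to\cO_v,\qquad c\otimes c'\mapsto c\,\overline{c'}.
\]
It sends $t-\theta^{q^i}$ to $\theta-\bar\theta^{q^i}\neq0$, so $\beta_v(\Gamma)\in\GL_r(L_v)$ is defined. By the definition of $\Psi_{v,J}$,
\begin{equation}\label{E:beta}
\bar\Phi(\theta)\Psi_{v,J}^{-1}(V\otimes L_v)=\beta_v(\Gamma)(Y\otimes L_v).
\end{equation}

Let $\mathcal Y\subseteq\cF^r$ be the span of $\Gamma(Y\otimes1)$, and put $V':=\mathcal Y_0$. Choose a matrix $\Xi$ over $S$ whose columns form a basis of $\mathcal Y$ and such that the columns of $\rho_0(\Xi)$ form a basis of $V'$. The columns of $\Gamma^{-1}\Xi$ satisfy the linear equations defining $Y$, taken with coefficients in $R\otimes1$. Hence the columns of $\beta_v(\Xi)$ lie in the space \eqref{E:beta}.

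Now $\beta_v(\Xi)\equiv\rho_0(\Xi)\pmod v$, and this reduction has rank $\dim V$ for almost all $v$. So the space \eqref{E:beta} has the same reduction as $V'$, and the lemma follows from \eqref{E:factor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sub}]
The good places have density one, so the theorem follows from Lemma \ref{L:reduction} and Proposition \ref{P:pair}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Ogus}]
Lemma \ref{L:crys}(iii) shows that (i) implies (ii), and (ii) clearly implies (iii). Assume (iii). The line spanned by $(\xi,1)$ in $\HDR(M\oplus\mathbf 1)$ satisfies the hypothesis of Theorem \ref{T:sub}. It is therefore equal to $\HDR(N)$ for a one-dimensional submotive $N$ of $M\oplus\mathbf 1$.

The last coordinate does not vanish on $\HDR(N)$, so $N$ has a generator $(\alpha,1)$ with $\alpha\in\cF^r$. The stability of $N$ means that $\tau^m(\alpha)=\alpha$. By Lemma \ref{L:descent}, $\alpha=\sum_i(c_i\otimes1)\alpha_i$ with $c_i\in L$ and $\alpha_i\in M^\tau$. Then $\Phi^{-1}\alpha=\sum_i(c_i\otimes1)\alpha_i^{(1)}$ is regular along the diagonal, and $\HDR(N)$ is spanned by $(\sum_ic_i[\alpha_i],1)$. Hence $\xi=\sum_ic_i[\alpha_i]$.
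\end{proof}

\subsection{Applications}
Applying Theorem \ref{T:Ogus} and Lemma \ref{L:Tate}(ii) to $M^\vee\otimes M'$, we obtain the crystalline counterpart of the theorem of Taguchi and Tamagawa.

\begin{corollary}
Let $M$ and $M'$ be $t$-motives over $L$. Then $\Hom(M,M')\otimes_AL$ is naturally isomorphic to the space of $L$-linear maps $\HDR(M)\to\HDR(M')$ which commute with $\varphi_v$ for almost all $v$.
\end{corollary}

We close with a result on Drinfeld modules. Let $\phi$ be a Drinfeld $A$-module of rank $r\ge2$ over $L$ and let $M=L\{\tau\}$ be its $t$-motive \cite{And86}. Then $\Phi$ has entries in $L[t]$ and $\Phi(\theta)$ has rank $r-1$. By Lemma \ref{L:crys}(ii), for almost all good $v$ the operator $\varphi_v$ is integral and reduces to $\cP_v\Phi(\theta)$. The image $\mathcal C_v\subset\FF_v^r$ of this reduction is a hyperplane, the analogue of the conjugate filtration. It can be constant on more than half of the places only in the presence of extra endomorphisms.

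\begin{corollary}
Suppose that there is a hyperplane $V\subset\HDR(M)$ whose reduction is $\mathcal C_v$ for all $v$ in a set of upper density greater than $1/2$. Then $\End_L(\phi)\ne A$.
\end{corollary}
\begin{proof}
Proposition \ref{P:pair}, with $V'$ the image of $\Phi(\theta)$, gives a submotive $N$ of dimension $r-1$. Assume that $\End_L(\phi)=A$ and put $\mathcal M:=M\otimes_{L[t]}L(t)$. Every non-zero left ideal of $L\{\tau\}$ has finite codimension, so $\mathcal M$ is a simple module over the twisted polynomial ring $L(t)\{\tau\}$. By Lemma \ref{L:Tate}(i), applied to $M^\vee\otimes M$, its endomorphism ring is $\FF_q(t)$.

Hence every $L(t)\{\tau\}$-submodule of $L\otimes_{\FF_q(t)}\mathcal M$ has the form $I\otimes\mathcal M$ for an $\FF_q(t)$-subspace $I\subseteq L$. If it is also stable under the first factor, then $I=0$ or $I=L$. On the other hand, $L\otimes_{\FF_q(t)}L(t)$ is a product of $m$ fields which are permuted cyclically by $\tau$, and one of them is $\cF$. The submodule generated by $N$ is stable under the first factor, and its $\cF$-component is $N$. This contradicts $0<\dim N<r$.
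\end{proof}

\begin{thebibliography}{ABB17}

\bibitem[And86]{And86} G. W. Anderson, \textit{$t$-motives}, Duke Math. J. \textbf{53} (1986), 457--502.

\bibitem[And04]{And04} Y. Andr\'e, \textit{Une introduction aux motifs (motifs purs, motifs mixtes, p\'eriodes)}, Panoramas et Synth\`eses 17, Soc. Math. France, 2004.

\bibitem[ABB17]{ABB17} F. Andreatta, L. Barbieri-Viale and A. Bertapelle, \textit{Ogus realization of $1$-motives}, J. Algebra \textbf{487} (2017), 294--316.

\bibitem[Bom74]{Bom74} E. Bombieri, \textit{Counting points on curves over finite fields (d'apr\`es S. A. Stepanov)}, S\'eminaire Bourbaki, Exp. 430, Lecture Notes in Math. 383, Springer, 1974, 234--241.

\bibitem[Bos01]{Bos01} J.-B. Bost, \textit{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{93} (2001), 161--221.

\bibitem[Chr79]{Chr79} G. Christol, \textit{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. \textbf{9} (1979), 141--145.

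\bibitem[Gek89]{Gek89} E.-U. Gekeler, \textit{On the de Rham isomorphism for Drinfeld modules}, J. Reine Angew. Math. \textbf{401} (1989), 188--208.

\bibitem[GL11]{GL11} A. Genestier and V. Lafforgue, \textit{Th\'eorie de Fontaine en \'egales caract\'eristiques}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{44} (2011), 263--360.

\bibitem[HJ20]{HJ20} U. Hartl and A.-K. Juschka, \textit{Pink's theory of Hodge structures and the Hodge conjecture over function fields}, in: $t$-Motives: Hodge Structures, Transcendence and Other Motivic Aspects, EMS Ser. Congr. Rep., 2020.

\bibitem[HK20]{HK20} U. Hartl and W. Kim, \textit{Local shtukas, Hodge--Pink structures and Galois representations}, in: $t$-Motives: Hodge Structures, Transcendence and Other Motivic Aspects, EMS Ser. Congr. Rep., 2020.

\bibitem[HB96]{HB96} D. R. Heath-Brown, \textit{An estimate for Heilbronn's exponential sum}, in: Analytic Number Theory, Vol. 2, Progr. Math. 139, Birkh\"auser, 1996, 451--463.

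\bibitem[Mit92]{Mit92} D. A. Mit'kin, \textit{Stepanov method of the estimation of the number of roots of some equations}, Math. Notes \textbf{51} (1992).

\bibitem[Ogu82]{Ogu82} A. Ogus, \textit{Hodge cycles and crystalline cohomology}, in: Hodge Cycles, Motives, and Shimura Varieties, Lecture Notes in Math. 900, Springer, 1982, 357--414.

\bibitem[Pap08]{Pap08} M. A. Papanikolas, \textit{Tannakian duality for Anderson--Drinfeld motives and algebraic independence of Carlitz logarithms}, Invent. Math. \textbf{171} (2008), 123--174.

\bibitem[Ros19]{Ros19} J. Rosen, \textit{The completed finite period map and Galois theory of supercongruences}, Int. Math. Res. Not. IMRN (2019), no. 23.

\bibitem[Ros20]{Ros20} J. Rosen, \textit{A finite analogue of the ring of algebraic numbers}, J. Number Theory \textbf{208} (2020), 59--71.

\bibitem[Tag95]{Tag95} Y. Taguchi, \textit{The Tate conjecture for $t$-motives}, Proc. Amer. Math. Soc. \textbf{123} (1995), 3285--3287.

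\bibitem[Tam94]{Tam94} A. Tamagawa, \textit{Generalization of Anderson's $t$-motives and Tate conjecture}, RIMS K\^oky\^uroku \textbf{884} (1994), 154--159.

\bibitem[Tan18]{Tan18} Y. Tang, \textit{Cycles in the de Rham cohomology of abelian varieties over number fields}, Compos. Math. \textbf{154} (2018), 850--882.

\end{thebibliography}

\end{document}
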